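# A massless phase for U(N) lattice Yang–Mills theory in four and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that U(N) lattice Yang–Mills theory with the Wilson action has no mass gap in dimension $d\ge4$ once the inverse 't Hooft coupling exceeds a constant that depends only on $d$. In every periodic infinite-volume limit, the plaquette covariance is square-summable but not summable. In the same regime, static charges in the determinant representation are deconfined at zero temperature. Both results extend, with a group-dependent threshold, to every closed subgroup of U(N) that contains the scalars.

## 1. Introduction

### 1.1 The result

Let $d\ge4$, $D=d-1$ and $N\ge1$. Let $G\subseteq \mathrm U(N)$ be a closed subgroup containing all the matrices $e^{it}I$. For even integers $T\ge L\ge4$, put $\Sigma=(\mathbb Z/L)^D$ and $\Lambda=(\mathbb Z/T)\times\Sigma$. The first coordinate is called time. The Wilson measure in 't Hooft scaling is

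$$
Z^{-1}\prod_{p}w(U_p)\prod_e dU_e,\qquad w(U)=e^{b\operatorname{Re}\operatorname{Tr}U},\qquad b=N\beta .
$$

Here $dU_e$ is Haar measure on $G$ and $U_p$ is the holonomy around the plaquette $p$. For $v\in\Sigma$, let $\mathcal P_v$ be the determinant of the holonomy along the loop $(\mathbb Z/T)\times\{v\}$. This is the determinant Polyakov loop.

**Theorem.** *There are $\beta_0=\beta_0(d,G)$ and $C=C(d)$ such that the following hold for all $\beta\ge\beta_0$. If $G=\mathrm U(N)$, then $\beta_0$ depends only on $d$.*

**(a) No mass gap.** *Take any subsequential weak limit of the Wilson measures as $T=L\to\infty$, and any plaquette $p$. Put $C_p(y)=\operatorname{Cov}(\operatorname{Im}\operatorname{Tr}U_p,\operatorname{Im}\operatorname{Tr}U_{p+y})$. Then*

$$
\sum_{y\in\mathbb Z^d}C_p(y)^2\le\beta^{-2}\qquad\text{and}\qquad\sum_{y\in\mathbb Z^d}|C_p(y)|=\infty .
$$

**(b) Deconfinement.** *For all even $T\ge L\ge4$ and all $v,v'\in\Sigma$,*

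$$
\mathbb E\big[\mathcal P_v\overline{\mathcal P_{v'}}\big]\ge e^{-CT/\beta}.
$$

By (a), the covariance tends to zero but is not $O(|y|^{-d-\varepsilon})$ for any $\varepsilon>0$. The exponent $d$ is that of a free photon. Part (b) is a perimeter law. Letting $T\to\infty$, it bounds the energy of two opposite determinant charges by $C/\beta$, uniformly in their distance and in the volume.

### 1.2 Previous results and what is new

*Strong coupling.* Osterwalder and Seiler [OS] proved exponential decay of correlations at small $\beta$ for every compact group. A range of $\beta$ independent of $N$ was obtained for SU(N) and SO(N) by Shen, Zhu and Zhu [SZZ], and for U(N), with free boundary conditions, by Nissim [N].

*Weak coupling, abelian group.* For U(1) in $d=4$ with the Villain action, deconfinement is due to Guth [G] and to Fröhlich and Spencer [FS], who also proved masslessness. King [K] proved deconfinement for the Wilson action. This theory rests on abelian duality.

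*Weak coupling, non-abelian groups.* Borgs and Seiler [BS] proved deconfinement for U(N) and SU(N) at positive temperature, that is, at fixed $T$. Their threshold diverges with $T$. Finite groups have exponential decay at weak coupling [AC]. In $d=3$, the groups considered here confine at every coupling [F, C2], and a recent preprint [To] gives the area law for them.

*What is new.* Physically, one expects the centre of U(N) to carry a massless photon at weak coupling. To my knowledge, however, neither (a) nor (b) had been proved for U(N) for any $N\ge2$, even with an $N$-dependent threshold. Exponential decay at all couplings in $d=4$ is posed for every compact non-abelian $G\subseteq\mathrm U(N)$ in [C1, Problem 5.1], and is described as suspected for U(N) in the introduction of [N]. Since $2i\operatorname{Im}\operatorname{Tr}U_p=\operatorname{Tr}U_p-\operatorname{Tr}U_{p^{-1}}$, part (a) shows that it fails for every U(N). Together with [OS], this gives a zero-temperature phase transition.

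The theorem says nothing about SU(N) or the Clay problem. It concerns periodic boundary conditions, and (b) concerns Polyakov loops. No lower bound for rectangular Wilson loops is claimed.

### 1.3 Method

The starting point is the key idea of [N]. Write $U_e=e^{i\theta_e/N}Q_e$ with $Q_e\in\mathrm{SU}(N)$, and regard $\theta$ as an abelian gauge field, with an inverse coupling of order $\beta$ uniformly in $N$, in the environment $Q$. At weak coupling the correlations of $Q$ are not under control, so we need an argument that does not use them. It has three ingredients.

1. A large-field bound in operator norm, uniform in $N$, shows that the monopoles of $\theta$ are rare (Section 2). It comes from a diamagnetic inequality in the spirit of [BFS].
2. A nonlinear version of Gaussian domination [FSS] bounds the time increment of any smoothed observable by a variance under *independent* noise (Section 3).
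3. The monopoles in a time slice are removed by minimum-weight matching, as in the decoding of the toric code [DKLP]. We show that the result is stable under the noise (Section 4).

Part (b) then follows from a trial state with Dirac's Coulomb dressing [Di]. Part (a) follows from a Ward identity and a sum-rule argument of Goldstone type. The picture of a photon protected by an emergent magnetic conservation law comes from physics [HI, DHM].

**Conventions.** The constants $c,C>0$ depend only on $d$ and may change from line to line. We assume $\beta\ge\beta_0$ and enlarge $\beta_0$ finitely many times. Only in Lemma 2 can this depend on $G$.

We fix $r=1/100$ and write $\|\cdot\|$ for the operator norm. Forms are real cochains of the cubical complex, with coboundary $\mathrm d$, adjoint $\mathrm d^*$, inner product $\langle\cdot,\cdot\rangle$ and $\ell^k$ norms $\|\cdot\|_k$. A cube is a 3-cell. We freely use Hölder's inequality for Schatten norms, the Efron–Stein inequality and the Gaussian Poincaré inequality.

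## 2. The transfer operator and large fields

Let $\mathsf E$ be the set of positively oriented edges of $\Sigma$. Give $\mathbb V=M_N(\mathbb C)^{\mathsf E}$ the real inner product $x\cdot y=\sum_e\operatorname{Re}\operatorname{Tr}(x_ey_e^*)$. A gauge transformation $\gamma\in G^\Sigma$ acts isometrically on $\mathbb V$ by $(\gamma x)_e=\gamma_vx_e\gamma_{v'}^{-1}$ for $e=(v,v')$.

We use three operators on $L^2(G^{\mathsf E})$.

- $K$ has kernel $K(x,y)=e^{b\,x\cdot y}$. This kernel is continuous and positive semidefinite, so $K$ is positive and trace class.
- $V$ is multiplication by $\prod_{p\subset\Sigma}w(x_p)$.
- For a one-dimensional character $\chi$ of $G^\Sigma$, $P_\chi f(x)=\int\chi(\gamma)f(\gamma^{-1}x)\,d\gamma$. This is the orthogonal projection onto the functions with $f(\gamma x)=\chi(\gamma)f(x)$. It commutes with $K$ and $V$. We write $P$ when $\chi=1$.

Suppose two consecutive time slices carry configurations $x$ and $y$, and the edges between them carry $\gamma$. The plaquettes between the slices have holonomies $(\gamma y)_ex_e^{-1}$ and total weight $K(x,\gamma y)$. Integrating against $\chi(\gamma)\,d\gamma$ gives the kernel of $KP_\chi$. Hence, with $\mathcal T=V^{1/2}KV^{1/2}$ and $\chi(\gamma)=\det\gamma_v/\det\gamma_{v'}$,

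$$
Z=\operatorname{Tr}\big[(\mathcal TP)^T\big],\qquad \mathbb E\big[\mathcal P_v\overline{\mathcal P_{v'}}\big]=Z^{-1}\operatorname{Tr}\big[(\mathcal TP_\chi)^T\big]. \tag{1}
$$

For a conjugation-invariant probability measure $\nu$ on $G$, put $w_\nu(U)=\int w(UW)\,\nu(dW)$.

**Lemma 1.** *Let $S$ be a set of plaquettes that all contain a given coordinate direction. For any such measures $\nu_p$,*

$$
\mathbb E\prod_{p\in S}\frac{w_{\nu_p}(U_p)}{w(U_p)}\le1 .
$$

*Proof.* The construction above works in every direction, so assume that the given direction is time. Reversing a plaquette replaces $\nu_p$ by its image under inversion, so orientations do not matter.

Replacing the weights turns the kernel $K(x,y)$ at time step $t$ into an average of kernels $K(W^{-1}x,y)$, where $W\in G^{\mathsf E}$ acts by left multiplication on each edge. These translations are unitary and commute with $K$. So $K$ is replaced by $K^{1/2}A_tK^{1/2}$ with $\|A_t\|\le1$.

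The modified partition function is therefore $\operatorname{Tr}\prod_t\big(A_t\,K^{1/2}PVK^{1/2}\big)$. By Hölder's inequality it is at most $\operatorname{Tr}\big[(K^{1/2}PVK^{1/2})^T\big]=Z$. ∎

**Lemma 2.** *For every set $S$ of plaquettes,*

$$
\mathbb P\big(\|U_p-I\|>r\text{ for all }p\in S\big)\le e^{-c\beta N|S|}.
$$

*For $G=\mathrm U(N)$, the required lower bound on $\beta$ does not depend on $N$.*

*Proof.* We find $\nu$ and $\kappa_G>0$, both independent of $\beta$, such that

$$
w_\nu(U)\ge\kappa_G\,e^{br^2/4}\,w(U)\qquad\text{whenever }\|U-I\|>r. \tag{2}
$$

Such a $U$ has a unit eigenvector $\xi_0$ whose eigenvalue $\lambda$ satisfies $1-\operatorname{Re}\lambda>r^2/2$. In particular $w(U)\le e^{b(N-r^2/2)}$. For general $G$, (2) therefore holds with $\nu$ equal to Haar measure and $\kappa_G=\nu\{\operatorname{Re}\operatorname{Tr}W\ge N-r^2/4\}$.

For $G=\mathrm U(N)$, let $\nu$ instead be the law of $W=I+(\zeta-1)\xi\xi^*$, where $\zeta$ and $\xi$ are independent and uniform on the unit spheres of $\mathbb C$ and $\mathbb C^N$. Put $\eta=r^2/20$. The event

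$$
|\xi^*\xi_0|^2\ge1-\eta,\qquad|\zeta-\bar\lambda|\le\eta
$$

has probability at least $\eta^{N-1}\cdot\eta/\pi$. On this event $|\xi^*U\xi-\lambda|\le2\eta$, so

$$
\operatorname{Re}\operatorname{Tr}(UW)-\operatorname{Re}\operatorname{Tr}U=\operatorname{Re}\big[(\zeta-1)\,\xi^*U\xi\big]\ge1-\operatorname{Re}\lambda-5\eta\ge r^2/4 .
$$

Thus (2) holds with $\kappa_G=\eta^N/\pi$.

Choose $\beta_0$ so that $\kappa_Ge^{br^2/4}\ge e^{br^2/8}$. For U(N), an absolute constant suffices because $b=N\beta$. At least $|S|/d$ plaquettes of $S$ contain a common direction. Apply (2) and Lemma 1 to them. ∎

## 3. Nonlinear Gaussian domination

Let $x$ be the configuration on slice $0$. Let $y$ be the configuration on slice $1$, gauge transformed by the edge variables between the two slices. By the computation leading to (1), the law of $(x,y)$ is

$$
\rho(dx,dy)=Z^{-1}K(x,y)M(x,y)\,dx\,dy, \tag{3}
$$

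where $M$ is the real symmetric kernel of the positive operator $V^{1/2}\mathcal T^{T-1}PV^{1/2}$. In particular $x$ and $y$ have the same law.

Let $g\in\mathbb V$ be a centred Gaussian vector with covariance $b^{-1}\mathrm{Id}$, independent of the gauge field. Put

$$
z=x+g,\qquad z^e=z\text{ with the coordinate }z_e\text{ reset to }x_e .
$$

For a bounded measurable $\varphi:\mathbb V\to\mathbb C$, define

$$
\tilde\varphi(x)=\mathbb E_g\,\varphi(x+g),\qquad\mathcal D(\varphi)=\sum_{e\in\mathsf E}\mathbb E\,|\varphi(z)-\varphi(z^e)|^2 .
$$

The law of $g$ is gauge invariant. So if $\varphi$ transforms by a character $\chi$, then so does $\tilde\varphi$.

**Proposition 3.** $\ \mathbb E_\rho|\tilde\varphi(x)-\tilde\varphi(y)|^2\le\mathbb E\operatorname{Var}_g\varphi(x+g)\le\mathcal D(\varphi)$.

*Proof.* The second inequality is the Efron–Stein inequality, since $z^e$ does not depend on $g_e$.

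For the first, let $\ell_x(g)=e^{b\,x\cdot g-b\,x\cdot x/2}$ be the density of the Gaussian law shifted by $x$, relative to the unshifted law. Then $\ell_x\ell_y=K(x,y)\,\ell_{x+y}$. Define

$$
\psi_g(x)=\ell_x(g)\big(\varphi(g-x)-\tilde\varphi(x)\big).
$$

Shifting $g$ by $x+y$ gives

$$
\mathbb E_g\big[\psi_g(x)\overline{\psi_g(y)}\big]=K(x,y)\,\mathbb E_g\Big[\big(\varphi(y+g)-\tilde\varphi(x)\big)\overline{\big(\varphi(x+g)-\tilde\varphi(y)\big)}\Big].
$$

Write $\varphi(x+g)=\tilde\varphi(x)+\Delta_x$, so that $\mathbb E_g\Delta_x=0$. The right side then equals

$$
K(x,y)\Big(\mathbb E_g\big[\Delta_y\overline{\Delta_x}\big]-|\tilde\varphi(x)-\tilde\varphi(y)|^2\Big).
$$

Integrate against $Z^{-1}M(x,y)\,dx\,dy$. The left side is nonnegative because $M$ is a positive operator. Hence

$$
\mathbb E_\rho|\tilde\varphi(x)-\tilde\varphi(y)|^2\le\big|\mathbb E[\Delta_y\overline{\Delta_x}]\big|\le\mathbb E|\Delta_x|^2 ,
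$$

by Cauchy–Schwarz and the equality of the marginals. ∎

## 4. Removing the monopoles

### 4.1 The abelian field

For an invertible matrix $A$, let $\operatorname{ang}(A)$ be the sum of the principal arguments of its eigenvalues. It is conjugation invariant, and

$$
|\operatorname{ang}A|\le\pi N,\qquad e^{i\operatorname{ang}A}=\det A/|\det A| .
$$

If $\|A-I\|<1$, then $\operatorname{ang}A=\operatorname{Im}\operatorname{Tr}\log A$. If $k\le4$ and $\|A_j-I\|\le3r$ for all $j$, then

$$
\operatorname{ang}\big(A_1^{\pm1}\cdots A_k^{\pm1}\big)=\sum_j\pm\operatorname{ang}A_j . \tag{4}
$$

Indeed, the product stays within $1/2$ of $I$, so both sides are continuous on this convex set of tuples. They agree modulo $2\pi$, and they agree when every $A_j=I$.

For a configuration $u$ of invertible edge matrices on $\Sigma$ or $\Lambda$, define a 1-form and a 2-form by their values on positively oriented cells:

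$$
\theta_e(u)=\operatorname{ang}(u_e),\qquad F_p(u)=\operatorname{ang}(u_p).
$$

The form $F$ is gauge invariant, and $F\equiv\mathrm d\theta\pmod{2\pi}$. So the *monopole form* $\mathrm dF/2\pi$ is integer valued. It is bounded by $3N$.

Almost surely all coordinates of $z$ are invertible. Functions of $z$ defined below are set to zero on the exceptional null set. Put

$$
\alpha_e=\operatorname{ang}(x_e^{-1}z_e),\qquad\sigma_e=\beta\operatorname{Im}\operatorname{Tr}(x_e^{-1}g_e).
$$

Identify $\Sigma$ with slice $0$, and let $1_e$ be the indicator 1-form of $e$. Call a plaquette $p$ of $\Lambda$ *bad* if $\|U_p-I\|>r$, or if $p$ contains an edge $e\in\mathsf E$ with $\|g_e\|>r$. Let $\mathcal B$ be the set of bad plaquettes.

**Lemma 4.**

1. *Let $\hat U$ be $U$ with slice $0$ replaced by $z$ or by some $z^e$. Then $\mathrm dF(\hat U)=0$ on every cube with no bad face.*
2. *If $p\subset\Sigma$ is not bad, then $F_p(z)-F_p(z^e)=\alpha_e(\mathrm d1_e)_p$.*

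*Proof.* Both statements are gauge invariant. On a cube with no bad face, choose a gauge in which $U=I$ on the four vertical edges and on three bottom edges. The last bottom edge is then within $r$ of $I$, and the top edges are within $2r$. So $\hat U$ is within $3r$ of $I$ on all edges of the cube. By (4), $F=\mathrm d\theta$ there, which proves 1.

For 2, choose a gauge in which $U=I$ on three edges of $p$. By (4), $F_p=(\mathrm d\theta)_p$ for both $z$ and $z^e$. If $e$ is an edge of $p$, then (4) also gives $\operatorname{ang}z_e-\operatorname{ang}x_e=\alpha_e$. Otherwise both sides of 2 vanish. ∎

**Lemma 5.** *For every set $S$ of plaquettes, $\mathbb P(S\subseteq\mathcal B)\le e^{-c\beta N|S|}$. Moreover,*

$$
\mathbb E\alpha_e^2\le5/\beta,\qquad\mathbb E\sigma_e^2=\beta,\qquad\mathbb E[\alpha_e\sigma_e]\ge3/4 .
$$

*Proof.* The matrix $H=x_e^{-1}g_e$ has the same law as $g_e$. The unit sphere of $\mathbb C^N$ has a $1/4$-net with at most $9^{2N}$ points, and $\|H\|\le2\max\operatorname{Re}(\xi^*H\xi')$ over $\xi,\xi'$ in the net. Each $\operatorname{Re}(\xi^*H\xi')$ is Gaussian with variance $1/b$. Hence

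$$
\mathbb P(\|H\|>r)\le9^{4N}e^{-br^2/8}\le e^{-c\beta N}. \tag{5}
$$

Suppose $S\subseteq\mathcal B$. Then either at least half of the plaquettes of $S$ have $\|U_p-I\|>r$, or at least $|S|/(4d)$ of their edges have $\|g_e\|>r$. There are at most $C^{|S|}$ choices of these subsets. Lemma 2, (5) and the independence of the $g_e$ give the first claim.

On the convex set $\{\|H\|\le r\}$, the function $\operatorname{Im}\operatorname{Tr}\log(I+H)$ is $2\sqrt N$-Lipschitz in the Hilbert–Schmidt norm. Compose it with the nearest-point projection onto this set. The resulting extension has the same Lipschitz constant. It is odd under entrywise complex conjugation, so it has mean zero. By the Gaussian Poincaré inequality, its second moment is at most $4N/b=4/\beta$. Thus

$$
\mathbb E\alpha_e^2\le4/\beta+\pi^2N^2e^{-c\beta N}\le5/\beta .
$$

The variable $\sigma_e$ is centred Gaussian with variance $\beta^2N/b=\beta$. Finally, on $\{\|H\|\le r\}$ we have $\alpha_e=\sum_{k\ge1}(-1)^{k+1}k^{-1}\operatorname{Im}\operatorname{Tr}H^k$. Averaging over the symmetry $H\mapsto e^{it}H$ shows that the terms with $k\ge2$ are orthogonal to $\sigma_e$ on this event. Therefore

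$$
\mathbb E[\alpha_e\sigma_e]-1=\mathbb E\big[(\alpha_e-\sigma_e/\beta)\,\sigma_e\,;\ \|H\|>r\big].
$$

By Cauchy–Schwarz and (5), this is at most $CN\sqrt\beta\,e^{-c\beta N}\le1/4$ in absolute value. ∎

### 4.2 The corrected magnetic field

Fix an ordering of the plaquettes of $\Sigma$. For a configuration $z$ on $\Sigma$, consider the integer 2-forms $n$ on $\Sigma$ with

$$
\mathrm dn=\mathrm dF(z)/2\pi .
$$

One such form is $(F-\mathrm d\theta)/2\pi$. Let $n(z)$ be the lexicographically first among those of minimal $\ell^1$ norm, and define

$$
B(z)=F(z)-2\pi n(z).
$$

The form $B$ is closed and gauge invariant, and it depends on a single time slice. Comparison with $(F-\mathrm d\theta)/2\pi$ gives the crude bound

$$
\|B\|_\infty\le CNL^D. \tag{6}
$$

The next proposition says that $B$ responds to the noise on one edge almost exactly as the curl of a real-valued vector potential would.

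**Proposition 6.** *For each $e\in\mathsf E$ there are an event $\mathcal X_e$ and a random integer 1-form $a_e$ on $\Sigma$, equal to zero on $\mathcal X_e$, such that*

$$
B(z)-B(z^e)=\mathrm d\,(\alpha_e1_e+2\pi a_e)\qquad\text{outside }\mathcal X_e. \tag{7}
$$

*They satisfy, for every deterministic 1-form $f$,*

$$
\mathbb P(\mathcal X_e)\le e^{-c\beta L},\qquad\sum_e\mathbb E\langle a_e,f\rangle^2\le e^{-c\beta}\|f\|_2^2 . \tag{8}
$$

*Moreover, $\mathbb E\,B_p(z)^2\le CN^2$ for every plaquette $p$ of $\Sigma$.*

*Proof.* Write $n=n(z)$ and $n'=n(z^e)$, and put

$$
k=\big(F(z)-F(z^e)-\alpha_e\,\mathrm d1_e\big)/2\pi,\qquad\omega=k-(n-n').
$$

Let $\Gamma_0$ be the set of plaquettes of $\Sigma$ that contain $e$. The form $k$ is integer valued and bounded by $2N$. By Lemma 4 it is supported on $\Gamma_0\cap\mathcal B$. Since

$$
B(z)-B(z^e)=\alpha_e\,\mathrm d1_e+2\pi\omega,
$$

the integer form $\omega$ is closed. We must write it as $\mathrm da_e$ with $a_e$ small.

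Call two plaquettes of $\Lambda$ adjacent if they lie in a common 4-cell. This graph has bounded degree. Since $d\ge4$, any two faces of a cube are adjacent, and $\Gamma_0$ is connected. Let $\Gamma$ be the connected component containing $\Gamma_0$ in

$$
\Gamma_0\cup\mathcal B\cup\operatorname{supp}n\cup\operatorname{supp}n' ,
$$

and let $\kappa=|\Gamma\cap\mathcal B|$.

*Step 1: $n=n'$ outside $\Gamma$.* Let $\xi=(n-n')1_{\Gamma^c}$, and consider a cube of $\Sigma$. If the cube has a face in $\Gamma$, then $\xi$ vanishes on all its faces. If it has no face in $\Gamma$, then it does not contain $e$, so $\mathrm d\xi=\mathrm dn-\mathrm dn'=0$ there. Thus $\xi$ is closed.

It follows that $n-\xi$ and $n'+\xi$ are admissible for $z$ and $z^e$ respectively. They arise by exchanging $n$ and $n'$ outside $\Gamma$, so the sum of their $\ell^1$ norms is $\|n\|_1+\|n'\|_1$. Hence both are minimizers. The lexicographic order is invariant under addition. So $n\preceq n-\xi$ and $n'\preceq n'+\xi$ force $\xi=0$. In particular $\operatorname{supp}\omega\subseteq\Gamma$.

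*Step 2: the size of $\Gamma$ is controlled by $\kappa$.* Let $\mathcal A$ be the event that $\mathcal B$ contains a connected set of $T/2$ plaquettes. At most $C^j$ connected sets of size $j$ contain a given plaquette. Since $L\le T$, Lemma 5 gives

$$
\mathbb P(\mathcal A)\le CT^d\,C^{T/2}e^{-c\beta NT/2}\le e^{-c'\beta T}. \tag{9}
$$

Assume that $\mathcal A$ does not occur. Every plaquette of $\Gamma$ that does not lie in slice $0$ is bad, and the centres of adjacent plaquettes differ in time by at most $1$. Hence $\Gamma$ contains no plaquette of slice $T/2$.

Let $\hat U$ be $U$ with slice $0$ replaced by $z$, and let $m=\mathrm dF(\hat U)/2\pi$. Let $m_\Gamma$ equal $m$ on the cubes with a face in $\Gamma$, and zero on the other cubes. By Lemma 4, every cube on which $m\ne0$ has a bad face. This has two consequences.

- $\|m_\Gamma\|_1\le CN\kappa$.
- On a 4-cell that contains a plaquette of $\Gamma$ we have $m_\Gamma=m$, and on any other 4-cell $m_\Gamma=0$. So $m_\Gamma$ is closed.

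Define an integer 2-form on $\Sigma$ by

$$
n^\circ_p=-\sum_{t=0}^{T/2-1}m_\Gamma([t,t+1]\times p).
$$

For a cube $q$ of $\Sigma$, sum the identity $\mathrm dm_\Gamma([t,t+1]\times q)=0$ over $0\le t<T/2$. Since $m_\Gamma$ vanishes on slice $T/2$, this gives $\mathrm dn^\circ=m_\Gamma|_\Sigma$.

We also have $\mathrm d(n1_\Gamma)=m_\Gamma|_\Sigma$, because $n1_\Gamma=n$ on every cube with a face in $\Gamma$. Therefore $n1_{\Gamma^c}+n^\circ$ is admissible for $z$. Minimality of $n$ gives

$$
\|n1_\Gamma\|_1\le\|n^\circ\|_1\le CN\kappa .
$$

The same argument applies to $n'$. So outside $\mathcal A$,

$$
\|n1_\Gamma\|_1+\|\omega\|_1\le CN\kappa,\qquad|\Gamma|\le CN\kappa+2d. \tag{10}
$$

*Step 3: the tail of $\kappa$.* On $\mathcal A^c\cap\{\kappa=j\}$ with $j\ge1$, (10) leaves at most $C^{Nj}$ possibilities for the pair $(\Gamma,\Gamma\cap\mathcal B)$. By Lemma 5,

$$
\mathbb P(\mathcal A^c,\ \kappa=j)\le C^{Nj}e^{-c\beta Nj}\le e^{-c'\beta Nj}. \tag{11}
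$$

The factor $N$ in the exponent of Lemma 2 is what makes this step uniform in $N$.

For a given $p$, choose $e$ to be one of its edges. Then $p\in\Gamma$, so $|B_p(z)|\le CN(1+\kappa)$ outside $\mathcal A$. Together with (6), (9) and (11), this proves $\mathbb E B_p(z)^2\le CN^2$.

*Step 4: filling in $\omega$.* Let $Q_j(e)\subset\Sigma$ be the box of side $l_j=C_0Nj$ centred at an endpoint of $e$. Here $C_0=C_0(d)$ is a large even integer. Define

$$
\mathcal X_e=\mathcal A\cup\{l_\kappa>L-2\}.
$$

By (9) and (11), $\mathbb P(\mathcal X_e)\le e^{-c\beta L}$. Work outside $\mathcal X_e$. If $\kappa=0$, then $\omega=0$ by (10), and we set $a_e=0$.

Suppose $\kappa=j\ge1$. Then $Q=Q_j(e)$ is an embedded box. By (10) and the connectedness of $\Gamma$, the support of $\omega$ lies in its interior. Integrating $\omega$ in the axial gauge gives an integer 1-form $a$ on $Q$ with $\mathrm da=\omega$ and $\|a\|_\infty\le\|\omega\|_1\le Cl_j$.

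The restriction of $a$ to $\partial Q$ is closed, and $\partial Q$ is simply connected because $D\ge3$. So $a=\mathrm d\psi$ on $\partial Q$, for an integer function $\psi$ with $|\psi|\le Cl_j^2$. Extend $\psi$ by zero to the interior vertices. Let $a_e=a-\mathrm d\psi$ on $Q$, and $a_e=0$ elsewhere. Since $a_e$ vanishes on $\partial Q$, we have $\mathrm da_e=\omega$ on all of $\Sigma$. This proves (7).

The form $a_e$ is supported in $Q_j(e)$ and bounded by $Cl_j^2$. Hence

$$
\langle a_e,f\rangle^2\le Cl_j^{D+4}\sum_{e'\subset Q_j(e)}f_{e'}^2 .
$$

Take expectations using (11), and sum over $e$:

$$
\sum_e\mathbb E\langle a_e,f\rangle^2\le C\sum_{j\ge1}(Nj)^{2D+4}e^{-c\beta Nj}\,\|f\|_2^2\le e^{-c'\beta}\|f\|_2^2 .\qquad∎
$$

Combining (8) with Lemma 5 gives, for every 1-form $f$,

$$
\sum_e\mathbb E\,\langle\alpha_e1_e+2\pi a_e,\,f\rangle^2\le C\beta^{-1}\|f\|_2^2 . \tag{12}
$$

## 5. Proof of part (b)

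Let $J$ be the integer 1-form of a shortest path from $v$ to $v'$ in $\Sigma$. Let $\mathcal E$ be its orthogonal projection onto the closed 1-forms. Then $J=\mathcal E+\mathrm d^*h$ for some real 2-form $h$.

The closed 1-forms on $\Sigma$ are the orthogonal sum of the gradients and the constant forms. Computing the two projections in Fourier space gives

$$
\|\mathcal E\|_2^2\le\frac1{L^D}\sum_{k\ne0}\frac{4}{\sum_i(2-2\cos k_i)}+DL^{2-D}\le C,
$$

where $k$ runs over the dual torus and we used $D\ge3$.

Define

$$
\varphi(z)=\exp\big(i\langle\theta(z),J\rangle-i\langle B(z),h\rangle\big).
$$

The first term in the exponent gives the phase of the determinant along the path, and $B$ is gauge invariant. So $\varphi$ and $\tilde\varphi$ transform by the character $\chi(\gamma)=\det\gamma_v/\det\gamma_{v'}$.

We have $\theta(z)-\theta(z^e)\equiv\alpha_e1_e\pmod{2\pi}$, and $\langle a_e,J\rangle$ is an integer. So outside $\mathcal X_e$, (7) gives

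$$
\frac{\varphi(z)}{\varphi(z^e)}=\exp\big(i\alpha_eJ_e-i\langle\alpha_e1_e+2\pi a_e,\,J-\mathcal E\rangle\big)=\exp\big(i\langle\alpha_e1_e+2\pi a_e,\,\mathcal E\rangle\big).
$$

By (8) and (12),

$$
\delta:=\mathcal D(\varphi)\le C\beta^{-1}\|\mathcal E\|_2^2+4DL^De^{-c\beta L}\le C/\beta .
$$

Since $|\varphi|=1$ almost everywhere, $\operatorname{Var}_g\varphi(x+g)=1-|\tilde\varphi(x)|^2$. Proposition 3 therefore gives

$$
\operatorname{Re}\mathbb E_\rho\big[\overline{\tilde\varphi(x)}\,\tilde\varphi(y)\big]=\mathbb E|\tilde\varphi(x)|^2-\tfrac12\mathbb E_\rho|\tilde\varphi(x)-\tilde\varphi(y)|^2\ge1-\tfrac32\delta .
$$

Now regard $\tilde\varphi$ as a multiplication operator. It has norm at most $1$, commutes with $V$, and satisfies $\tilde\varphi P=P_\chi\tilde\varphi$. By (3),

$$
\mathbb E_\rho\big[\overline{\tilde\varphi(x)}\,\tilde\varphi(y)\big]=Z^{-1}\operatorname{Tr}\big[\tilde\varphi^*\,(\mathcal TP_\chi)\,\tilde\varphi\,(\mathcal TP)^{T-1}\big].
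$$

By Hölder's inequality, the absolute value of the right side is at most $\big(Z^{-1}\operatorname{Tr}[(\mathcal TP_\chi)^T]\big)^{1/T}$. With (1), we conclude that

$$
\mathbb E\big[\mathcal P_v\overline{\mathcal P_{v'}}\big]\ge\big(1-\tfrac32\delta\big)^T\ge e^{-CT/\beta}.\qquad∎
$$

## 6. Proof of part (a)

In this section $T=L$, the parameters $N$ and $\beta$ are fixed, and $\mathbb E_\infty$ denotes the given limit state. It is invariant under all lattice symmetries. Define the 2-form

$$
s_p=\beta\operatorname{Im}\operatorname{Tr}U_p .
$$

It has mean zero, because a reflection bisecting $p$ reverses its orientation.

### 6.1 Square-summability

Let $f$ be a finitely supported 2-form on the plaquettes parallel to $p$. Apply Lemma 1 with $\nu_{p'}$ the point mass at $e^{itf_{p'}/N}I$. The resulting expectation, as a function of $t$, is maximal at $t=0$. Its second derivative there is therefore nonpositive, which says

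$$
\mathbb E\langle s,f\rangle^2\le\frac\beta N\sum_{p'}f_{p'}^2\,\mathbb E\operatorname{Re}\operatorname{Tr}U_{p'}\le\beta\|f\|_2^2 . \tag{13}
$$

This passes to the limit. So convolution by $C_p$ is a positive operator of norm at most $1/\beta$ on $\ell^2(\mathbb Z^d)$. Applying it to a point mass gives $\sum_yC_p(y)^2\le\beta^{-2}$.

### 6.2 A Ward identity

Let $f$ be a finitely supported spatial 1-form. Orient the plaquette $[t,t+1]\times e$ so that its boundary contains $e$ positively at time $t+1$. Put

$$
X_t(f)=\sum_ef_e\,s_{[t,t+1]\times e},\qquad Y_t(f)=\sum_{p\subset\Sigma}(\mathrm df)_p\,s_{\{t\}\times p}.
$$

Let $\partial_{f,t}$ be the derivative at $\varepsilon=0$ along the flow $U_e\mapsto e^{i\varepsilon f_e/N}U_e$ on slice $t$. This flow shifts the abelian field by $\varepsilon f$. It preserves Haar measure because $G$ contains the scalars. Integration by parts gives, for smooth $O$,

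$$
\mathbb E[\partial_{f,t}O]=\mathbb E\big[O\,\big(Y_t(f)+X_{t-1}(f)-X_t(f)\big)\big]. \tag{14}
$$

Let $\Theta$ be the time reflection in slice $0$, and let $\tau$ be the forward time shift of observables. Then $\Theta Y_0=Y_0$ and $\Theta X_0=-X_{-1}$.

### 6.3 A test observable

Fix a finitely supported 2-form $h$ on $\mathbb Z^D$, and view it on $\Sigma$ for large $L$. Put

$$
\mathcal E=\mathrm d^*h,\qquad\varphi(z)=\langle B(z),h\rangle,\qquad\Phi=\tilde\varphi(x).
$$

Then $\Phi$ is a smooth, real, gauge-invariant function of slice $0$. By Proposition 6, $\mathbb E\Phi^2$ is bounded uniformly in $L$. Outside $\mathcal X_e$, (7) gives

$$
\varphi(z)-\varphi(z^e)=\alpha_e\mathcal E_e+2\pi\langle a_e,\mathcal E\rangle .
$$

By (6) and (8), the events $\mathcal X_e$ contribute at most a power of $L$ times $e^{-c\beta L}$ to the sums below. We write this error as $o_L(1)$. Proposition 3, gauge invariance and (12) give

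$$
\mathbb E(\tau\Phi-\Phi)^2\le C\beta^{-1}\|\mathcal E\|_2^2+o_L(1). \tag{15}
$$

Differentiating the Gaussian density shows that the derivative of $\tilde\varphi$ in a direction $\dot x$ is $\mathbb E_g[\varphi(x+g)\,b\,g\cdot\dot x]$. For $\dot x_e=i\mathcal E_ex_e/N$ we have $b\,g\cdot\dot x=\sum_e\mathcal E_e\sigma_e$. Also $\mathbb E[\varphi(z^e)\sigma_e]=0$, since $z^e$ does not depend on $g_e$. Using Lemma 5, Cauchy–Schwarz and (8),

$$
\mathbb E[\partial_{\mathcal E,0}\Phi]=\sum_e\mathcal E_e\,\mathbb E\big[(\varphi(z)-\varphi(z^e))\,\sigma_e\big]\ge\Big(\tfrac34-2\pi\sqrt\beta\,e^{-c\beta}\Big)\|\mathcal E\|_2^2-o_L(1).
$$

By reflection, $\mathbb E[\Phi X_{-1}]=-\mathbb E[\Phi X_0]$. So (14) yields

$$
\mathbb E\big[\Phi\,\big(Y_0(\mathcal E)-2X_0(\mathcal E)\big)\big]\ge\tfrac12\|\mathcal E\|_2^2-o_L(1). \tag{16}
$$

### 6.4 Summability leads to a contradiction

Suppose that $\sum_y|C_p(y)|<\infty$ for some $p$. By symmetry, this then holds for all $p$.

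Split $\mathcal E=\sum_i\mathcal E^i$ according to edge direction, and split $Y_0(\mathcal E)=\sum_{i<j}Y^{ij}$ according to plaquette direction. Let $\mathcal L$ be the finite list of observables $X_0(\mathcal E^i)$ and $Y^{ij}$. For $A\in\mathcal L$, define

$$
\mathcal S(A)=\sum_{t\ge0}\mathbb E_\infty\big[\Theta A\cdot\tau^tA\big].
$$

By our assumption, this series converges absolutely.

*Step 1: a lower bound.* We claim that $\mathcal S(A)\ge0$ and

$$
\|\mathcal E\|_2\le C\beta^{-1/2}\sum_{A\in\mathcal L}\mathcal S(A)^{1/2}. \tag{17}
$$

Given slices $0$ and $T/2$, the two halves of the torus are independent and are mirror images in law. So $\mathbb E[\Theta A\cdot A']$ is a symmetric positive semidefinite form on real observables supported in times $[0,T/2]$.

Consider the formal real span of the translates $\tau^tA$, with $t\ge0$ and $A\in\mathcal L\cup\{\Phi\}$. These observables have second moments bounded in $L$. So along a further subsequence, the form converges on this span to a positive semidefinite form $(\cdot,\cdot)$.

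The shift $\tau$ is symmetric for this form, and $(\tau^tW,\tau^tW)$ is bounded in $t$ for each $W$ in the span. Iterating the inequality $(\tau W,\tau W)^2\le(W,W)(\tau^2W,\tau^2W)$ shows that $\tau$ is a contraction. It therefore defines a self-adjoint contraction on the associated Hilbert space.

For $0<\lambda<1$, the operator $1-\lambda\tau$ is positive and invertible. By Cauchy–Schwarz,

$$
(\Phi,A)^2\le\big(\Phi,(1-\lambda\tau)\Phi\big)\sum_{t\ge0}\lambda^t(A,\tau^tA),
$$

and the sum is nonnegative. Let $\lambda\uparrow1$. The sum tends to $\mathcal S(A)$. The first factor tends to $\frac12\lim_L\mathbb E(\tau\Phi-\Phi)^2$. So by (15),

$$
(\Phi,A)^2\le C\beta^{-1}\|\mathcal E\|_2^2\,\mathcal S(A).
$$

Since $\Theta\Phi=\Phi$, inserting this in the limit of (16) proves (17). Inequality (17) involves only $h$ and the state $\mathbb E_\infty$, so the choice of the further subsequence plays no role in what follows.

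*Step 2: slowly varying test forms.* Fix a nonzero real $\psi\in C_c^\infty(\mathbb R^D)$. Let $h$ equal $\psi(y/R)$ on the $(1,2)$-plaquette based at $y$, and zero on plaquettes in other directions. Only $\mathcal E^1$ and $\mathcal E^2$ are nonzero, and each is a first difference of $\psi(\cdot/R)$. As $R\to\infty$, for $i=1,2$ and each fixed $y$,

$$
\|\mathcal E^i\|_2^2\asymp R^{D-2},\qquad\|\mathcal E^i(\cdot+y)-\mathcal E^i\|_2^2+\|\mathrm d\mathcal E^i\|_2^2=O(R^{D-4}). \tag{18}
$$

We show that $\mathcal S(A)=o(R^{D-2})$ for every $A\in\mathcal L$.

For the observables $Y^{ij}$, Young's inequality gives

$$
\mathcal S(Y^{ij})\le\beta^2\sum_y|C_p(y)|\;\|\mathrm d\mathcal E\|_2^2=O(R^{D-4}).
$$

For $X_0(\mathcal E^i)$, let $p$ be a plaquette spanned by time and direction $i$, and put $\bar C(t)=\beta^2\sum_{y\in\mathbb Z^D}C_p(t,y)$. By (18) and dominated convergence,

$$
\frac{\mathbb E_\infty[X_0(\mathcal E^i)X_t(\mathcal E^i)]}{\|\mathcal E^i\|_2^2}=\beta^2\sum_yC_p(t,y)\frac{\langle\mathcal E^i,\mathcal E^i(\cdot+y)\rangle}{\|\mathcal E^i\|_2^2}\longrightarrow\bar C(t), \tag{19}
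$$

with convergence in $\ell^1$ as a function of $t$.

For $t\ge2$, the observable $X_0(\mathcal E^i)$ does not depend on slice $t$. So (14), passed to the limit, gives

$$
\mathbb E_\infty\big[X_0(\mathcal E^i)\big(X_t(\mathcal E^i)-X_{t-1}(\mathcal E^i)\big)\big]=\mathbb E_\infty\big[X_0(\mathcal E^i)\,Y_t(\mathcal E^i)\big].
$$

By Cauchy–Schwarz, (13) and (18), the right side is $O(R^{D-3})$. Dividing by $\|\mathcal E^i\|_2^2$ and using (19), we get $\bar C(t)=\bar C(t-1)$ for all $t\ge2$. Since $\bar C$ is summable, it follows that $\bar C(t)=0$ for all $t\ge1$. Using $\Theta X_0=-X_{-1}$ and (19) once more,

$$
\mathcal S\big(X_0(\mathcal E^i)\big)=-\sum_{t\ge1}\mathbb E_\infty\big[X_0(\mathcal E^i)X_t(\mathcal E^i)\big]=o(R^{D-2}).
$$

The right side of (17) is therefore $o(R^{(D-2)/2})$, while its left side is of order $R^{(D-2)/2}$. This contradiction proves $\sum_y|C_p(y)|=\infty$ and completes the proof of the theorem. ∎
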